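# Traces of Cartan Developments Determine a Path up to Conjugacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A linear map from $\mathbb R^d$ into a matrix algebra develops a path into a matrix, whose trace does not change when the path is conjugated by another path. The Lyons–Sidorova conjecture, in the form given by Boedihardjo, Geng and Wang and recently proved by Boguslavskaya, rests on the fact that these traces, taken over matrices of all sizes, recognise the conjugates of a line segment.

We prove that traces recognise every conjugacy class, and that one matrix size suffices. Two continuous paths of bounded variation are conjugate if and only if their developments into $\mathfrak{su}(16)$ have the same traces. No regularity or genericity is assumed, and the number $16$ does not depend on $d$. When one of the paths is a Jordan curve, $\mathfrak{su}(3)$ suffices and is optimal. We also show that the Lyons–Sidorova property can be tested in a given complex matrix Lie algebra precisely when that algebra is not solvable.

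The proof combines Titchmarsh's convolution theorem, the area formula and an arithmetic phase retrieval argument.

## 1. Introduction

The *signature* of a continuous path $\gamma:[0,T]\to V=\mathbb R^d$ of bounded variation (BV) is the tensor series
$$S(\gamma)=\sum_{n\ge0}\int_{0<t_1<\dots<t_n<T}d\gamma_{t_1}\otimes\cdots\otimes d\gamma_{t_n}.$$
It turns concatenation into multiplication [Che57] and determines the path up to tree-like pieces [HL10]. Signatures therefore form a group, which is a continuous analogue of a free group.

This group has a natural family of finite dimensional representations. Given a linear map $F:V\to M_N(\mathbb C)$, the *Cartan development* $U_F(\gamma)$ is the terminal value of the solution to $dU=U\,F(d\gamma)$ with $U_0=I$. Developments of all sizes together determine the signature [CL16]. This article concerns their traces
$$W_\gamma(F)=\operatorname{tr}U_F(\gamma).$$
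These are the Floquet discriminants of the periodic linear systems driven by $\gamma$. For a closed path, they are the Wilson loops of constant connections. They depend only on the conjugacy class of $S(\gamma)$, so in particular they ignore the starting point of a loop.

### 1.1 Motivation: from the Lyons–Sidorova conjecture to an inverse spectral problem

Lyons and Sidorova [LS06] conjectured that $\log S(\gamma)$ has a finite radius of convergence for every tree-reduced BV path other than a line segment. Boedihardjo, Geng and Wang [BGW25] observed that the conjugates of segments must also be excluded. Using developments into $\mathfrak{sl}_m(\mathbb C)$ for all $m$, they showed that an infinite radius forces an infinite system of integral identities.

Boguslavskaya [Bog26] then proved the corrected conjecture. She first shows that, when the radius is infinite, every development of $\gamma$ has the same spectrum as the development of a segment. She then uses developments of unbounded size to construct a conjugating path. Her second step is one instance of a general inverse problem.

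**Question.** Do the traces $W_\gamma(F)$ determine an arbitrary BV path up to conjugacy? Can the size of the matrices be fixed in advance?

There are reasons to doubt the second part. The $n$-th level of the signature carries about $d^n/n$ independent linear conjugation invariants (see [DPR24]), whereas traces of a fixed size see only polynomially many. In each fixed dimension, the trace functions of distinct conjugacy classes satisfy linear relations [DK26]. For lattice paths, which are words in a free group, size two fails badly [Hor72], and Lawton, Louder and McReynolds [LLM17] conjectured that every fixed size fails.

### 1.2 Summary of main results and novelty

*Main results.* Both parts of the question have a positive answer.

(A) Our main result is that *two BV paths are conjugate if and only if their developments into $\mathfrak{su}(16)$ have the same traces* (Theorem 2.4). Thus the trace of one randomly chosen $16\times16$ development almost surely distinguishes two given non-conjugate paths. The theorem extends to Banach spaces. No fixed size works for all rough paths.

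(B) *The traces of $\mathfrak{sl}_2(\mathbb R)$-developments determine the length of the shortest path in a conjugacy class* (Corollary 3.2).

(C) For the conclusion of the Lyons–Sidorova conjecture, *it suffices that the logarithmic signature converge under developments into one non-solvable complex Lie algebra, and no solvable one will do* (Theorem 3.3). This weakens the hypothesis in [Bog26]. It also shows that the triangular developments of [BGW25] cannot settle the conjecture in any bounded size.

(D) *A rectifiable Jordan curve is determined up to conjugacy, among all BV paths, by its $\mathfrak{su}(3)$-traces*, and $3$ is the least such size (Theorem 4.1).

*Novelty.* We close the chain of simple root vectors used in [BGW25] into a cycle and take traces. This gives correlation functions of the vector measure $d\gamma$ in $V$. These suffice for a Jordan curve. They fail in general, because different passages through the same arc may cancel.

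To remove the cancellation, we attach an $\mathfrak{sl}_2$-development to each vertex of the cycle. Its exponential growth rate acts as a clock along the path. For a general BV path we know only this rate, and have no asymptotics precise enough to pass to a limit under an integral. The central step avoids such limits. The area formula turns the equality of traces into linear relations between *finitely many* entire functions, and these relations can be sorted by growth rate. We obtain correlations of the graph of the path, where nothing cancels. Finally, the level sets of a BV function give integer-valued data, for which correlations of bounded order suffice.

Several ingredients come from earlier work.

- Hyperbolic developments were used to recover length, under additional assumptions, in [HL10, LX17, BG23]. Exponential type plays a related role in the theory of multiplicative integrals [Bro71]. Medwed [Med26] recently recovered the length of any reduced BV path from the norms of its signature by another method, which we do not use.
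- Building a tree from a valuation is classical [MS84].
- Recovery of a compactly supported signal from triple correlations is also classical [YI92].
- The arithmetic Lemma 6.2 is a version of a theorem of Grünbaum–Moore [GM95] and Pebody [Peb04]. We include a proof.

### 1.3 Further questions

1. The least matrix size in Theorem 2.4 lies between $3$ and $16$, and we have not determined it. Is it $3$? For lattice paths this is a folklore question recorded in [LLM17].
2. For each $p>1$, is there a size $N(p)$ that works for all weakly geometric $p$-rough paths?
3. How stable is the recovery of a conjugacy class from approximate traces?

## 2. Developments and conjugacy classes

### 2.1 Definitions and basic properties

A *path* is a continuous BV path in the Euclidean space $V=\mathbb R^d$. We write $v$ for its total increment, which is a conjugacy invariant. A linear map $F:V\to M_N(\mathbb C)$ extends to tensors as an algebra homomorphism $\hat F$, and $U_F(\gamma)=\hat F(S(\gamma))$. The function $W_\gamma$ is entire in $F$.

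**Definition 2.1.** Two paths $\gamma,\beta$ are *conjugate* if $S(\beta)=hS(\gamma)h^{-1}$, where $h$ is the signature of a path. They are *$N$-trace equivalent* if $W_\gamma(F)=W_\beta(F)$ for every linear map $F:V\to\mathfrak{sl}_N(\mathbb C)$. The *cyclic length* $\ell(\gamma)$ is the infimum of the lengths of the paths conjugate to $\gamma$.

Since $\mathfrak{su}(N)$ is a real form of $\mathfrak{sl}_N(\mathbb C)$, trace equivalence can be tested on any subset of $\operatorname{Hom}(V,\mathfrak{su}(N))$ of positive Lebesgue measure.

**Lemma 2.2.** *Let $N\ge3$. Two $N$-trace equivalent paths have the same increment, and their traces agree for every $F:V\to M_n(\mathbb C)$ with $n\le N$.*

*Proof.* Take $F=z\alpha(\cdot)\operatorname{diag}(1,1,-2,0,\dots,0)$ with $\alpha\in V^*$. The coefficient of $z^3$ in $W_\gamma(F)$ is $-\alpha(v)^3$, so the increments agree. Adding $\alpha(\cdot)I$ to any $F$, with $\alpha$ complex-valued, multiplies both traces by $e^{\alpha(v)}$. Smaller matrices can be padded with zeros. ∎

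We use three known facts.

**(F1)** [HL10, BGLY16] One has $S(\gamma)=1$ if and only if $\gamma$ is *tree-like*, meaning that it factors through a continuous loop in a real tree.

**(F2)** [HL10, LZ21] Every signature $g$ is attained by a shortest path, whose length we denote by $|g|$. The metric $|g^{-1}h|$ makes the group of signatures a real tree.

**(F3)** [CM87] An isometry $g$ of a real tree without fixed points has a unique invariant line, called its *axis*. It translates the axis by its minimal displacement, which is positive. Every segment $[x,gx]$ contains a segment $[a,ga]$ of the axis.

We identify a path on $[0,T]$ with its extension to $\mathbb R$ given by $\gamma_{t+T}=\gamma_t+v$. We call it *cyclically reduced* if it has unit speed and $S(\gamma|_{[s,t]})\ne1$ for all real $s<t$. The paths $\gamma|_{[s,s+T]}$ are its *cyclic shifts*.

**Lemma 2.3.**

(i) *If $S(\gamma)\ne1$, then $\gamma$ is conjugate to a cyclically reduced path of length $\ell(\gamma)>0$.*

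(ii) *Two paths are conjugate if and only if they have cyclic shifts with the same signature.*

*Proof.* (i) Left multiplication by $g=S(\gamma)$ is an isometry without fixed points. It displaces $a$ by $|a^{-1}ga|$, so its minimal displacement is $\ell(\gamma)$. Choose $a$ on the axis. Then the axis of $g_0=a^{-1}ga$ passes through $1$. The prefix signatures of a unit speed shortest path for $g_0$ run along $[1,g_0]$. Those of its periodic extension therefore run along the axis at unit speed, and are distinct.

(ii) The shift at $s$ has signature $a^{-1}ga$, where $a=S(\gamma|_{[0,s]})$. This gives one direction. Conversely, let $S(\beta)=hgh^{-1}$, where we may assume $g\neq1$. The prefix signatures of $\gamma$ form a curve from $1$ to $g$, so they cover a fundamental segment of the axis of $g$. Likewise, some prefix signature $b$ of $\beta$ lies on the axis of $hgh^{-1}$. Hence $h^{-1}b=g^na$ for some integer $n$ and some prefix signature $a$ of $\gamma$. It follows that $b^{-1}S(\beta)b=a^{-1}ga$. ∎

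### 2.2 The main theorem

**Theorem 2.4.** *For continuous BV paths $\gamma,\beta$ in $\mathbb R^d$, the following are equivalent.*

(i) *The paths are conjugate.*

(ii) *The paths are $16$-trace equivalent.*

(iii) *$W_\gamma=W_\beta$ on a subset of $\operatorname{Hom}(\mathbb R^d,\mathfrak{su}(16))$ of positive measure.*

Only the implication (ii)⇒(i) needs proof. It is completed in Section 6.

**Corollary 2.5.**

(i) *There are linear functionals of the signature, $O_d(n^{255d})$ of them at level $n$, which together form a complete conjugacy invariant.*

(ii) *On a set of paths that is compact in $1$-variation, every continuous conjugation invariant function is a uniform limit of polynomials in the traces of $\mathfrak{su}(16)$-developments.*

(iii) *Conditions (i) and (ii) of Theorem 2.4 are equivalent in every real Banach space, with bounded maps $F$ and injective tensor norms.*

*Proof.* For (i), take the Taylor coefficients of $W_\gamma$, which is a function of $255d$ variables. Part (ii) follows from the Stone–Weierstrass theorem and the identity $\overline{W_\gamma(F)}=W_\gamma(\overline F)$.

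For (iii), let $q$ be a bounded linear map into some $\mathbb R^d$. Consider the pairs of shifts of $\gamma$ and $\beta$ whose images under $q$ have the same signature. By Theorem 2.4 and Lemma 2.3, they form a non-empty compact set. These sets have the finite intersection property, because finitely many maps $q$ can be combined into one. A common point gives two shifts with the same signature. ∎

**Remark 2.6.** No fixed $N$ works for all rough paths. The elements $x_j=\operatorname{ad}_{e_1}^je_2$ freely generate a Lie subalgebra. So, with $m=N^2$, the Lie polynomial
$$l=\sum_{\sigma\in\mathcal S_m}\operatorname{sgn}(\sigma)\operatorname{ad}_{x_{\sigma(1)}}\cdots\operatorname{ad}_{x_{\sigma(m)}}x_0$$
is non-zero. It alternates in more than $\dim\mathfrak{sl}_N$ arguments, so it vanishes under every $\mathfrak{sl}_N$-development. The pure rough path with signature $e^l$ is therefore $N$-trace equivalent to a constant path.

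**Remark 2.7.** Two cyclically reduced words give conjugate lattice paths only if they are cyclic permutations of each other, as one sees by comparing their axes. Theorem 2.4 is therefore incompatible with the conjecture of [LLM17] mentioned above. We do not try to optimise the size in this discrete case.

## 3. Length from $\mathfrak{sl}_2$-developments

For $x\in\mathbb R^2$, put
$$c(x)=\begin{pmatrix}x^1&x^2\\x^2&-x^1\end{pmatrix}.$$
This is a symmetric matrix with eigenvalues $\pm|x|$. Given a linear map $P:V\to\mathbb R^2$, define
$$M_{s,t}(\lambda)=U_{\lambda\,c\circ P}(\gamma|_{[s,t]})\in\mathrm{SL}_2(\mathbb C),\qquad\lambda\in\mathbb C.$$
For an entire function $f$, define its *type* by
$$\tau(f)=\limsup_{\lambda\to+\infty}\lambda^{-1}\log|f(\lambda)|.$$
The type of a matrix is the largest type of its entries. The main result of this section is the following.

**Theorem 3.1.** *Let $\gamma$ be cyclically reduced with period $T$. For almost every $P$, one has $P\gamma'\neq0$ almost everywhere, and*
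$$\tau(M_{s,t})=\int_s^t|P\gamma_u'|\,du\quad\text{for all }s<t,\qquad\tau(\operatorname{tr}M_{0,T})=\int_0^T|P\gamma_u'|\,du.$$

If $P$ has independent standard Gaussian entries, then $\mathbb E|Px|=\sqrt{\pi/2}\,|x|$. Together with Lemma 2.3, this gives the next formula. Both of its sides vanish when $S(\gamma)=1$.

**Corollary 3.2.** *For every path $\gamma$,*
$$\ell(\gamma)=\sqrt{2/\pi}\;\mathbb E\,\tau\big(\lambda\mapsto W_\gamma(\lambda\,c\circ P)\big).$$
*In particular, $2$-trace equivalent paths have the same cyclic length.*

### 3.1 An application to the Lyons–Sidorova conjecture

Write $\log S(\gamma)=\sum_nl_n$, where $l_n$ is a homogeneous Lie polynomial of degree $n$. We say that it *converges in $\mathfrak g$* if $\sum_n\hat F(l_n)$ converges for every linear map $F:V\to\mathfrak g$. An infinite radius of convergence implies convergence in every $\mathfrak g$. We regard a constant path as a segment.

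**Theorem 3.3.** *Let $d\ge2$ and let $\mathfrak g$ be a complex matrix Lie algebra. The following are equivalent.*

(i) *Every path whose logarithmic signature converges in $\mathfrak g$ is conjugate to a line segment.*

(ii) *$\mathfrak g$ is not solvable.*

*Proof.* Suppose $\mathfrak g$ is not solvable. It then contains a copy of $\mathfrak{sl}_2(\mathbb C)$. As the $l_n$ are Lie polynomials, convergence in $\mathfrak g$ implies convergence in $\mathfrak{sl}_2(\mathbb C)$. Thus, for each $P$, we have $M_{0,T}(\lambda)=e^{\Lambda(\lambda)}$, where $\Lambda(\lambda)=\lambda c(Pv)+O(\lambda^2)$ is entire and traceless.

The next step is the $2\times2$ case of the spectral growth theorem in [Bog26]. Let $\pm\mu$ be the eigenvalues of $\Lambda(\lambda)$, so that $q=\mu^2=-\det\Lambda$ is entire. Since $\|M_{0,T}(\lambda)\|\le e^{C|\lambda|}$, we have
$$\operatorname{Re}q\le(\operatorname{Re}\mu)^2\le C^2|\lambda|^2.$$
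By the Borel–Carathéodory inequality, $q$ is a polynomial of degree at most two. Hence $q=\lambda^2|Pv|^2$ and $\operatorname{tr}M_{0,T}=2\cosh(\lambda|Pv|)$.

Corollary 3.2 now gives $\ell(\gamma)=|v|$. By Lemma 2.3, $\gamma$ is conjugate to a path with increment $v$ and length $|v|$, which is a segment.

Suppose instead that $\mathfrak g$ is solvable. By Lie's theorem, all $\mathfrak g$-developments lie in one solvable group of triangular matrices. Take a non-trivial reduced word in a sufficiently deep derived subgroup of the free group on two letters. The corresponding lattice loop has non-trivial signature, so it is not conjugate to a segment. However, $U_{\lambda F}=I$ for all $\lambda$, and so $\hat F(l_n)=0$ for every $n$. ∎

### 3.2 Proof of Theorem 3.1

Let $\mathcal B$ be the algebra of entire functions satisfying $|f(\lambda)|\le Ce^{C|\operatorname{Re}\lambda|}$ for some $C$. Clearly $\tau(f+g)\le\max\{\tau(f),\tau(g)\}$. We need two further classical properties.

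**Lemma 3.4.** *For non-zero $f,g\in\mathcal B$, the types are finite, and:*

(i) $|f(\lambda)|\le e^{\tau(f)\operatorname{Re}\lambda}\sup_{i\mathbb R}|f|$ *whenever* $\operatorname{Re}\lambda\ge0$;

(ii) $\tau(fg)=\tau(f)+\tau(g)$.

*Proof.* For $a>\tau(f)$, the function $e^{-a\lambda}f(\lambda)$ is bounded on $i\mathbb R$ and on $\mathbb R_+$. Apply the Phragmén–Lindelöf principle in the two quadrants and then in the half-plane. This gives (i) and finiteness.

By the Paley–Wiener–Schwartz theorem [Hör90, Theorem 7.3.1], $f(\lambda)=\langle u,e^{\lambda x}\rangle$ for a compactly supported distribution $u$. The same theorem and (i) show that $\tau(f)=\max\operatorname{supp}u$. Titchmarsh's convolution theorem [Hör90, Theorem 4.3.3] says that this endpoint is additive under convolution. ∎

*Step 1: Choice of $P$.* Call a time $t$ *good* if $P\gamma_u=P\gamma_t$ implies $\gamma_u=\gamma_t$ for all $u\in\mathbb R$. Fix $t$. If $t$ is not good, then $P$ kills some vector $x=\gamma_u-\gamma_t$ with a coordinate $x^i\ne0$, and
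$$Pe_i=-\sum_{j\ne i}(x^j/x^i)Pe_j.$$
Once the other columns of $P$ are fixed, the right side is a locally Lipschitz function of $u$. Its range is therefore a null subset of $\mathbb R^2$.

By Fubini's theorem, for almost every $P$, almost every time is good and satisfies $P\gamma_t'\ne0$. Fix such a $P$ and put $\eta=P\gamma$.

*Step 2: A tree metric.* For a row vector $w$, the derivative of $|wM_{s,t}|^2$ in $t$ is at most $2|\operatorname{Re}\lambda|\,|\eta_t'|\,|wM_{s,t}|^2$. Hence
$$\|M_{s,t}(\lambda)\|\le\exp\Big(|\operatorname{Re}\lambda|\int_s^t|\eta'|\Big),$$
and the entries of $M_{s,t}$ lie in $\mathcal B$. Set $M_{t,s}=M_{s,t}^{-1}$ and $D(s,t)=\tau(M_{s,t})$. The function $D$ is symmetric and satisfies the triangle inequality.

Lemma 3.4(i), applied to matrix coefficients, gives $\|M_{s,t}(\lambda)\|\le e^{\lambda D(s,t)}$ for $\lambda>0$. As $\lambda\downarrow0$, the left side is $1+\lambda|\eta_t-\eta_s|+O(\lambda^2)$. Therefore
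$$|\eta_t-\eta_s|\le D(s,t)\le\int_s^t|\eta'|\qquad(s\le t).\tag{3.1}$$

Given four times $t_i$ and vectors $u_i\in\mathbb C^2$, put
$$[ij]=\det(M_{0,t_i}u_i,M_{0,t_j}u_j)=\det(u_i,M_{t_i,t_j}u_j)\in\mathcal B.$$
For $i\neq j$, this bilinear function of $(u_i,u_j)$ has type at most $D(t_i,t_j)$. It is non-zero modulo functions of smaller type. For generic vectors we thus have $\tau([ij])=D(t_i,t_j)$ for all six pairs. The Plücker relation $[12][34]=[13][24]-[14][23]$ and Lemma 3.4(ii) now give
$$D(t_1,t_2)+D(t_3,t_4)\le\max\{D(t_1,t_3)+D(t_2,t_4),\ D(t_1,t_4)+D(t_2,t_3)\}.$$

Let $h:\mathbb R\to\mathcal T$ be the map onto the metric quotient of $(\mathbb R,D)$. It is Lipschitz by (3.1). A connected metric space satisfying this four-point condition is a real tree [Chi01, Chapter 2], so $\mathcal T$ is a real tree.

*Step 3: The map $h$ is injective.* We first show that $h(a)=h(b)$ implies $\gamma_a=\gamma_b$. Let $a<b$, let $o=h(a)=h(b)$, and let $Z=[a,b]\cap h^{-1}(o)$. By (3.1), $\eta$ is constant on $Z$. Since $\eta'\ne0$ almost everywhere, $Z$ is null.

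Let $(a',b')$ be a component of $[a,b]\setminus Z$, and choose $m\in(a',b')$. Both $h([a',m])$ and $h([m,b'])$ contain the non-degenerate segment $[o,h(m)]$. The image under $h$ of the times that are not good has length zero. So we can choose points $p_k\to o$ of this segment outside that image.

Choose $a_k\in[a',m]$ and $b_k\in[m,b']$ with $h(a_k)=h(b_k)=p_k$. Then $a_k$ is good and $\eta_{a_k}=\eta_{b_k}$, so $\gamma_{a_k}=\gamma_{b_k}$. By compactness, $a_k\to a'$ and $b_k\to b'$. Hence $\gamma_{a'}=\gamma_{b'}$. Summing $\int\gamma'$ over all the components gives $\gamma_a=\gamma_b$.

Thus $\gamma$ factors through $h$. If $h(a)=h(b)$ with $a<b$, then $\gamma|_{[a,b]}$ is tree-like. By (F1), this contradicts cyclic reducedness.

*Step 4: Conclusion.* An injective curve in a real tree runs along a geodesic. Hence $D$ is additive over partitions of $[s,t]$, and (3.1) forces $D(s,t)=\int_s^t|\eta'|$.

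Finally, put $M=M_{0,T}$ and $L=\tau(M)>0$. Then $M^2=M_{0,2T}$ has type $2L$. The identity $(\operatorname{tr}M)M=M^2+I$ gives $\tau(\operatorname{tr}M)=L$. ∎

## 4. Cyclic developments and Jordan curves

We first treat a case without cancellation. It introduces the development used in the general proof.

**Theorem 4.1.** *Let $\gamma$ be a rectifiable simple closed curve in $\mathbb R^d$. Every path that is $3$-trace equivalent to $\gamma$ is conjugate to $\gamma$. The number $3$ cannot be replaced by $2$.*

### 4.1 The cyclic development

Let $\gamma$ be absolutely continuous on $[0,T]$ and extended periodically as before. For $r\ge2$, set
$$\mathcal C_r=\{\mathbf t\in\mathbb R^r:\ 0\le t_1<T,\ \ t_1<t_2<\dots<t_r<t_1+T\},\qquad t_{r+1}=t_1+T.$$
Given linear maps $F_1,\dots,F_r:V\to M_n(\mathbb C)$ and an $r$-linear form $\varphi$ on $V$, define
$$I_\gamma=\int_{\mathcal C_r}\operatorname{tr}\big(U_{F_1}(\gamma|_{[t_1,t_2]})\cdots U_{F_r}(\gamma|_{[t_r,t_{r+1}]})\big)\,\varphi(\gamma'_{t_1},\dots,\gamma'_{t_r})\,d\mathbf t.$$

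**Lemma 4.2.** *If $\gamma$ and $\beta$ are $N$-trace equivalent with $N\ge\max\{3,nr\}$, then $I_\gamma=I_\beta$.*

*Proof.* By linearity, take $\varphi=\alpha_1\otimes\cdots\otimes\alpha_r$. Let $E_{ij}$ be the $r\times r$ matrix units, with indices taken modulo $r$. Consider the development of size $nr$ given by
$$F_z(x)=\sum_{j=1}^rE_{jj}\otimes F_j(x)+\sum_{j=1}^rz_j\alpha_j(x)\,E_{j-1,j}\otimes I.$$

Expand $U_{F_z}(\gamma)$ around its block diagonal part by variation of constants. The coefficient of $z_1\cdots z_r$ uses each jump $j-1\to j$ exactly once. A term contributes to the trace only if the jumps occur in cyclic order.

Let $t_j$ be the time of the jump into block $j$, increased by $T$ if it precedes the jump into block $1$. The $r$ possible initial blocks then partition $\mathcal C_r$ up to a null set. By periodicity, the first and last factors merge under the trace. So the coefficient of $z_1\cdots z_r$ in $W_\gamma(F_z)$ is $I_\gamma$. Now apply Lemma 2.2. ∎

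### 4.2 Proof of Theorem 4.1

Parametrise $\gamma$ at unit speed on $[0,T]$, and let $\beta$ be $3$-trace equivalent to it. Then $\beta$ is closed. By Lemma 2.3 and Corollary 3.2, we may assume that $\beta$ is constant or cyclically reduced, with length $\ell(\gamma)\le T$. For $\xi\in V^*$, put
$$a(\xi)=\oint e^{i\xi(\gamma_t)}d\gamma_t,\qquad b(\xi)=\oint e^{i\xi(\beta_t)}d\beta_t.$$
These are the Fourier transforms of the vector measures $\gamma_*(d\gamma)$ and $\beta_*(d\beta)$. Since $\gamma$ is simple, the first has total variation measure $\gamma_*(dt)$. In particular, the analytic function $a$ is non-zero on a dense open set.

Let $r\in\{2,3\}$ and $\xi_1+\dots+\xi_r=0$. Apply Lemma 4.2 with $n=1$ and $F_j=i\zeta_j$, where $\zeta_{j-1}-\zeta_j=\xi_j$. Summing over the cyclic orders of $r$ points gives
$$a(\xi_1)\otimes\cdots\otimes a(\xi_r)=b(\xi_1)\otimes\cdots\otimes b(\xi_r).$$

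The case $r=2$ shows that $b=Ra$, where $R$ is smooth and unimodular on $\{a\neq0\}$. The case $r=3$ gives $R(\xi+\zeta)=R(\xi)R(\zeta)$ wherever all three terms are defined. Differentiating in $\xi$ shows that $\nabla R/R$ is a constant $iu$ with $u\in V$. After replacing $\beta$ by $\beta-u$, analyticity gives $b=R_0a$ for a constant $R_0$. Multiplicativity forces $R_0=1$.

The two vector measures therefore agree, and so $\gamma_*(dt)\le\beta_*(dt)$. The second measure has mass at most $T$, so equality holds. Thus $\beta$ stays on the curve $\gamma$, and $\beta=\gamma\circ\sigma$ for a continuous map $\sigma:\mathbb R\to\mathbb R$. This map is injective, because $\beta$ has no tree-like subpath. Both paths have unit speed, so $\sigma(t)=\pm t+\text{const}$. The minus sign would give $b=-a$. Hence $\beta$ is a cyclic shift of $\gamma$.

Finally, $\operatorname{tr}U=\operatorname{tr}U^{-1}$ in $\mathrm{SL}_2$, so $\gamma$ is $2$-trace equivalent to its reversal. The two are not conjugate, since $b=-a$ violates the identity for $r=3$. ∎

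## 5. Correlation identities for general paths

From now on, $\gamma$ and $\beta$ are $16$-trace equivalent. They have the same increment $v$ and the same cyclic length. If that length is $|v|$, both are conjugate to the same segment. We may therefore assume that both paths are cyclically reduced and neither is a segment.

Choose $P$ so that Theorem 3.1 holds for both paths. The function $\Delta(\lambda)=W_\gamma(\lambda\,c\circ P)$ is the same for $\beta$. Hence $P\gamma$ and $P\beta$ have the same length over one period. Rescale $P$ so that this length is $2\pi$.

Reparametrise each path by the arc length of its projection. Since $P\gamma'\ne0$ and $P\beta'\neq0$ almost everywhere, the paths remain absolutely continuous. Both now have period $2\pi$ and satisfy
$$\tau(M_{s,t})=t-s\quad(s<t),\qquad\operatorname{tr}M_{t,t+2\pi}=\Delta,\qquad\tau(\Delta)=2\pi.\tag{5.1}$$

The function $y^\gamma_t=\gamma_t-tv/2\pi$ is defined on the circle $\mathbb T=\mathbb R/2\pi\mathbb Z$. For $\kappa=(k,\xi)\in\mathbb Z\times V^*$, we now put
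$$a(\kappa)=\int_0^{2\pi}e^{ikt+i\xi(y^\gamma_t)}\,d\gamma_t\in V\otimes\mathbb C,$$
and we define $b(\kappa)$ in the same way from $\beta$. The factor $e^{ikt}$, which was absent in Section 4, separates different passages through the same point.

**Theorem 5.1.** *If $2\le r\le8$ and $\kappa_1+\dots+\kappa_r=0$, then*
$$\big(a(\kappa_1)\wedge a(\kappa_2)\big)\otimes a(\kappa_3)\otimes\cdots\otimes a(\kappa_r)=\big(b(\kappa_1)\wedge b(\kappa_2)\big)\otimes b(\kappa_3)\otimes\cdots\otimes b(\kappa_r).$$

### 5.1 A separation lemma

**Lemma 5.2.** *Let $i$ range over a finite set, and let $A_{i1},\dots,A_{ir}\in M_2(\mathcal B)$. Put $\delta_i=(\tau(A_{i1}),\dots,\tau(A_{ir}))$. Assume that, for every $i$, the entries of $\delta_i$ sum to $2\pi$ and $\operatorname{tr}\big(A_{i1}(\lambda)\cdots A_{ir}(\lambda)\big)=\Delta(\lambda)$. If constants $w_i$ satisfy*
$$\sum_iw_i\operatorname{tr}\big(A_{i1}(\lambda_1)\cdots A_{ir}(\lambda_r)\big)=0\quad\text{on }\mathbb C^r,$$
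*then $\sum_{i:\,\delta_i=\delta}w_i=0$ for every vector $\delta$.*

*Proof.* Fix a vector $\delta=(\delta^1,\dots,\delta^r)$ that occurs among the $\delta_i$. For each $j$, choose a linear projection $Q_j$ of the vector space $\mathcal B$ whose kernel is $\{f:\tau(f)<\delta^j\}$. The algebraic tensor power $\mathcal B^{\otimes r}$ embeds in the functions on $\mathbb C^r$. We may therefore apply $Q_1\otimes\cdots\otimes Q_r$ to the assumed identity.

If $\delta_i\ne\delta$, then $\tau(A_{ij})<\delta^j$ for some $j$, because the two vectors have the same sum. The $i$-th term is then killed.

If $\delta_i=\delta$, then $Q_jA_{ij}-A_{ij}$ has type less than $\delta^j$ for every $j$. On setting $\lambda_1=\dots=\lambda_r$, the $i$-th term becomes $w_i\Delta$ plus a function of type less than $2\pi$.

Consequently $\big(\sum_{\delta_i=\delta}w_i\big)\Delta$ has type less than $2\pi$. Since $\tau(\Delta)=2\pi$, the coefficient vanishes. ∎

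### 5.2 Proof of Theorem 5.1

Let $\varphi$ be an $r$-linear form such that $\varphi(x,\dots,x)=0$ for all $x\in V$. For $\mathbf t\in\mathcal C_r$, write
$$\delta(\mathbf t)=(t_{j+1}-t_j)_{j\le r},\qquad\Phi^\gamma(\mathbf t)=(\gamma_{t_{j+1}}-\gamma_{t_j})_{j\le r}\in V^r,$$
$$\varphi^\gamma(\mathbf t)=\varphi(\gamma'_{t_1},\dots,\gamma'_{t_r}),\qquad\Theta^\gamma_{\mathbf t}(\boldsymbol\lambda)=\operatorname{tr}\big(M_{t_1,t_2}(\lambda_1)\cdots M_{t_r,t_{r+1}}(\lambda_r)\big).$$
We use the same notation for $\beta$.

*Step 1: An identity of measures.* Apply Lemma 4.2 with $n=2$ and $F_j=\lambda_j\,c\circ P+i\zeta_jI$, where $\zeta_j\in V^*$. This is allowed because $2r\le16$. As functions of $(\zeta_j)$, the two sides are Fourier transforms of finite measures on $V^r$. Hence, for every $\boldsymbol\lambda\in\mathbb C^r$,
$$\Phi^\gamma_*\big(\Theta^\gamma_{\mathbf t}(\boldsymbol\lambda)\,\varphi^\gamma(\mathbf t)\,d\mathbf t\big)=\Phi^\beta_*\big(\Theta^\beta_{\mathbf t}(\boldsymbol\lambda)\,\varphi^\beta(\mathbf t)\,d\mathbf t\big).\tag{5.2}$$

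*Step 2: Reduction to finite sums.* We use the area formula in the following form [Fed69, 3.1.8 and 3.2.5]. Suppose that a continuous map $\Phi$ into a Euclidean space is differentiable, with positive $r$-dimensional Jacobian $J$, at every point of a Borel set $A\subset\mathbb R^r$. For integrable $g$, the measure $\Phi_*(g\mathbf 1_A\,d\mathbf t)$ then has density
$$x\mapsto\sum_{\mathbf t\in A\cap\Phi^{-1}(x)}g(\mathbf t)/J(\mathbf t)$$
with respect to the Hausdorff measure $\mathcal H^r$.

Let $A^\gamma\subset\mathcal C_r$ be the set where all the $\gamma'_{t_j}$ exist and $\varphi^\gamma\ne0$. On this set, the vectors $\gamma'_{t_j}$ are non-zero and not all parallel. A vector $(h_j)$ in the kernel of $D\Phi^\gamma$ satisfies $h_1\gamma'_{t_1}=\dots=h_r\gamma'_{t_r}$, so it must be zero. Thus $J^\gamma>0$ on $A^\gamma$.

Moreover, $J^\gamma\le2^r\prod_j|\gamma'_{t_j}|$ is integrable. Taking $g=J^\gamma$ shows that the fibre $A^\gamma_x=A^\gamma\cap(\Phi^\gamma)^{-1}(x)$ is finite for $\mathcal H^r$-almost every $x$. The same holds for $\beta$.

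Put $w^\gamma=\varphi^\gamma/J^\gamma$ and $w^\beta=\varphi^\beta/J^\beta$. Comparing densities in (5.2) gives, for almost every $x$,
$$\sum_{\mathbf t\in A_x^\gamma}w^\gamma(\mathbf t)\,\Theta^\gamma_{\mathbf t}(\boldsymbol\lambda)=\sum_{\mathbf t\in A_x^\beta}w^\beta(\mathbf t)\,\Theta^\beta_{\mathbf t}(\boldsymbol\lambda).\tag{5.3}$$
One null set serves for a countable dense set of $\boldsymbol\lambda$. Since the sums are finite, it serves for all $\boldsymbol\lambda$ by continuity.

*Step 3: Inserting the clock.* By (5.1), Lemma 5.2 applies to the difference of the two sides of (5.3). The vector of types attached to $\mathbf t$ is $\delta(\mathbf t)$. So the total weight carried by each value of $\delta(\mathbf t)$ is the same in $A^\gamma_x$ and in $A^\beta_x$.

Multiply these weights by a bounded Borel function $f(\delta,x)$, sum over $\delta$, and integrate in $x$. The area formula gives
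$$\int_{\mathcal C_r}f\big(\delta(\mathbf t),\Phi^\gamma(\mathbf t)\big)\,\varphi^\gamma(\mathbf t)\,d\mathbf t=\int_{\mathcal C_r}f\big(\delta(\mathbf t),\Phi^\beta(\mathbf t)\big)\,\varphi^\beta(\mathbf t)\,d\mathbf t.\tag{5.4}$$

*Step 4: Fourier form.* Extend $\varphi$ complex multilinearly, and write $\kappa_j=(k_j,\xi_j)$. Then
$$\varphi\big(a(\kappa_1),\dots,a(\kappa_r)\big)=\int_{\mathbb T^r}\exp\Big(i\sum_j\big(k_jt_j+\xi_j(y^\gamma_{t_j})\big)\Big)\varphi^\gamma(\mathbf t)\,d\mathbf t.$$
Split the torus according to the cyclic order of the points. After relabelling, each piece is $\mathcal C_r$, and the relabelled form still vanishes on the diagonal.

Because $\sum_j\kappa_j=0$, the exponential on each piece is a function of $\delta(\mathbf t)$ and $\Phi^\gamma(\mathbf t)$. It is the same function for $\beta$. By (5.4),
$$\varphi\big(a(\kappa_1),\dots,a(\kappa_r)\big)=\varphi\big(b(\kappa_1),\dots,b(\kappa_r)\big).$$
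Every form that alternates in its first two arguments is admissible, so the theorem follows. ∎

## 6. Proof of the main theorem

We keep the setting of Section 5. It remains to deduce from Theorem 5.1 that $\beta$ is a cyclic shift of $\gamma$, up to translation in $V$.

### 6.1 The relative phases

Let $K$ be the set of integers $k$ for which $a(k,\cdot)$ is not identically zero.

**Lemma 6.1.** *After a translation of $\beta$, there are unimodular numbers $R_k$ such that $b(k,\cdot)=R_k\,a(k,\cdot)$ for all $k\in\mathbb Z$. Moreover, $R_{k_1}\cdots R_{k_n}=1$ whenever $2\le n\le6$ and $k_1,\dots,k_n\in K$ sum to zero.*

*Proof.* The vectors $a(\kappa)$ do not all lie on one complex line. Otherwise all the Fourier coefficients of $\gamma'$ would do so, and $\gamma$ would stay on a real line. Being cyclically reduced, it would then be a segment.

Put $\Omega=\{\kappa:a(\kappa)\ne0\}$. For each $\kappa\in\Omega$, choose $\kappa^*$ with $a(\kappa)\wedge a(\kappa^*)\ne0$. Note that $a(-\kappa)=\overline{a(\kappa)}$, and likewise for $b$.

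Apply Theorem 5.1 to $(\kappa,\kappa^*,-\kappa,-\kappa^*)$. Its left side is non-zero, so $b(\kappa)=R(\kappa)a(\kappa)$ for some $R(\kappa)\ne0$, and $R(-\kappa)=\overline{R(\kappa)}$. Exchanging the two paths shows that $b=0$ outside $\Omega$.

Now let $\kappa_1,\dots,\kappa_n\in\Omega$ sum to zero, with $n\le6$. Applying Theorem 5.1 to $(\kappa_1,\kappa_1^*,\kappa_2,\dots,\kappa_n,-\kappa_1^*)$ gives
$$|R(\kappa_1^*)|^2\,R(\kappa_1)\cdots R(\kappa_n)=1.$$
Comparing the tuples $(\kappa,-\kappa)$ and $(\kappa,-\kappa,\kappa,-\kappa)$ shows that $|R|=1$ on $\Omega$. Hence
$$R(\kappa_1)\cdots R(\kappa_n)=1.\tag{6.1}$$

For $k\in K$, the analytic function $a(k,\cdot)$ is non-zero on a dense open set, on which $R(k,\cdot)$ is smooth. For $(k,\xi),(l,\zeta)\in\Omega$ and small $\varepsilon\in V^*$, the four-term case of (6.1) reads
$$\frac{R(k,\xi+\varepsilon)}{R(k,\xi)}=\frac{R(l,\zeta+\varepsilon)}{R(l,\zeta)}.$$
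Thus $\nabla_\xi R/R$ is a single constant $iu$ on $\Omega$, with $u\in V$.

Replace $\beta$ by $\beta-u$. This preserves (6.1) and makes each $R(k,\cdot)$ locally constant. By analyticity, $b(k,\cdot)=R_k\,a(k,\cdot)$ for a constant $R_k$. For $k\notin K$, put $R_k=1$. The last claim follows from (6.1) by choosing generic $\xi_1,\dots,\xi_n$ with sum zero. ∎

### 6.2 An arithmetic lemma

On a general set of integers, relations of bounded length do not force $R_k=e^{ik\theta}$. The additional input is integrality, used as in [GM95, Peb04]. For a measure $\mu$ on $\mathbb T$, write $\hat\mu(k)=\int e^{ikt}d\mu$.

**Lemma 6.2.** *Let $(\mu_i)_{i\in I}$ and $(\nu_i)_{i\in I}$ be families of finitely supported integer-valued signed measures on $\mathbb T$. Suppose that*
$$\hat\mu_{i_1}(k_1)\cdots\hat\mu_{i_n}(k_n)=\hat\nu_{i_1}(k_1)\cdots\hat\nu_{i_n}(k_n)\tag{6.2}$$
*for all indices, whenever $2\le n\le6$ and $k_1+\dots+k_n=0$. Then a single rotation of $\mathbb T$ takes every $\mu_i$ to $\nu_i$.*

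*Proof.* *Step 1: The same statement on $\mathbb Z/m$.* Let $\Lambda\subset\mathbb Z/m$ be the union of the supports of the $\hat\mu_i$. The measures take rational values, so Galois conjugation shows that $\Lambda$ is stable under multiplication by units.

By the case $n=2$, the $\hat\nu_i$ vanish outside $\Lambda$, and $\hat\nu_i=\rho\,\hat\mu_i$ on $\Lambda$. Here $\rho$ is unimodular and independent of $i$, and $\rho(-k)=\rho(k)^{-1}$. By (6.2), the product of $\rho$ over any two to six elements of $\Lambda$ with sum zero equals $1$.

Let $H$ be a subgroup generated by an element of $\Lambda$. All generators of $H$ then lie in $\Lambda$. By the Chinese remainder theorem, every element of $2H$ is a sum of two generators of $H$. Any remaining element of $H$ is a sum of three. Define
$$\chi_H(x)=\prod_j\rho(u_j),\qquad\text{where }x=\sum_ju_j\text{ is a sum of two or three generators}.$$
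Two such expressions for $x$ give a relation with at most six terms, so $\chi_H$ is well defined. Also $\chi_H(0)=1$.

If $u$ is a generator, then one of $x$ and $x+u$ lies in $2H$. A relation with at most $2+3+1$ terms therefore gives $\chi_H(x+u)=\chi_H(x)\rho(u)$. So $\chi_H$ is a character of $H$ that agrees with $\rho$ on the generators.

For two such subgroups $H$ and $H'$, relations with at most $3+3$ terms show that $\chi_H=\chi_{H'}$ on $H\cap H'$. Write $\chi_H(x)=e^{2\pi is_Hx/m}$. Then $s_H\equiv s_{H'}$ modulo $\gcd(|H|,|H'|)$. Pairwise compatible congruences have a common solution, so there is an $s$ with $s\equiv s_H$ modulo $|H|$ for every $H$. Hence $\rho(k)=e^{2\pi isk/m}$ on $\Lambda$, and translation by $s$ takes each $\mu_i$ to $\nu_i$.

*Step 2: The circle.* The rotations that work for a given $i$ form a closed set. By compactness, we may assume that $I$ is finite. We may also assume that not all the measures vanish. Let $X$ be the union of their supports.

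The subgroup $\Gamma\subset\mathbb T$ generated by $X$ is isomorphic to $\mathbb Z^e\times\mathbb Z/q$ for some $e$ and $q$. Map $\mathbb Z^e$ to $\mathbb Z$ by a generic homomorphism, and reduce modulo a large prime $p\nmid q$. This gives a homomorphism $\psi:\Gamma\to\mathbb Z/pq$ that is injective on the finite set $X+X-X$.

Condition (6.2) says that the two product measures have the same image under $(t_1,\dots,t_n)\mapsto(t_2-t_1,\dots,t_n-t_1)$. This property is preserved by $\psi$. By Step 1, some translation $s$ takes every $\psi_*\mu_i$ to $\psi_*\nu_i$.

Necessarily $s=\psi(\theta)$ for some $\theta\in X-X$. The rotation of $\mu_i$ by $\theta$ and the measure $\nu_i$ are both supported in $X+X-X$, and they have the same image under $\psi$. They are therefore equal. ∎

### 6.3 Completing the proof of Theorem 2.4

Put
$$m^\gamma(k,\xi)=\int_0^{2\pi}e^{ikt+i\xi(y^\gamma_t)}dt.$$
The integrand is periodic and absolutely continuous, so its derivative has integral zero. This gives
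$$\big(k-\xi(v)/2\pi\big)\,m^\gamma(k,\xi)=-\xi\big(a(k,\xi)\big).$$
The same identity holds for $\beta$ and $b$.

Let $k\ne0$. The factor on the left is then non-zero for a dense set of $\xi$. By Lemma 6.1, $m^\beta(k,\cdot)=R_k\,m^\gamma(k,\cdot)$, and both sides vanish if $k\notin K$. Uniqueness of Fourier transforms on $V$ now yields, for every Borel set $B\subset V$,
$$\int_0^{2\pi}e^{ikt}\,\mathbf 1_B(y^\beta_t)\,dt=R_k\int_0^{2\pi}e^{ikt}\,\mathbf 1_B(y^\gamma_t)\,dt\qquad(k\ne0).\tag{6.3}$$
Again both sides vanish if $k\notin K$.

Take $B=\{y:y^j>u\}$, where $1\le j\le d$ and $u\in\mathbb R$. Almost every level set of a continuous BV function on $\mathbb T$ is finite. For almost every $u$, the distributional derivatives of $\mathbf 1_B(y^\gamma)$ and $\mathbf 1_B(y^\beta)$ are therefore finite integer combinations of Dirac masses. Call them $\mu_{j,u}$ and $\nu_{j,u}$.

By (6.3), we have $\hat\nu_{j,u}(k)=R_k\,\hat\mu_{j,u}(k)$, and both sides vanish unless $k\in K\setminus\{0\}$. Lemma 6.1 shows that these families satisfy (6.2). Lemma 6.2 then provides a single $\theta$ such that, for every $j$ and almost every $u$, the function
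$$t\mapsto\mathbf 1\{(y^\beta_t)^j>u\}-\mathbf 1\{(y^\gamma_{t-\theta})^j>u\}$$
is constant almost everywhere.

Integrating in $u$ shows that the continuous function $y^\beta_t-y^\gamma_{t-\theta}$ is constant. Hence $\beta_t-\gamma_{t-\theta}$ is constant. So $\beta$ is a translate of a cyclic shift of $\gamma$, and the two paths are conjugate. ∎
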